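\documentclass[reqno]{amsart}
\usepackage{lmodern}
\usepackage[T5]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\hP}{\widehat{P}}
\newcommand{\rprod}{{\textstyle\prod'}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[Bounded towers and the new doomsday conjecture]{Bounded towers in the Adams spectral sequence and the new doomsday conjecture}
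\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that, at every prime, the $\alpha_0$-towers that start in positive stems on a given line of the Adams spectral sequence have bounded height from some fixed page on. We also prove that, for every $s$, Minami's new doomsday conjecture holds for at least half of the $\p^0$-families of filtration at most $s$, counted by dimension.
\end{abstract}
\maketitle

\section{Introduction}
Let $p$ be a prime and $A$ the mod $p$ Steenrod algebra. We write $\Ext^{s,t}$ for $\Ext_A^{s,t}(\fp,\fp)$ and $E_r^{s,t}$ for the Adams spectral sequence of the sphere. The power operation
\[
\p^0:\Ext^{s,t}\to\Ext^{s,pt},
\]
written $Sq^0$ when $p=2$, arranges classes into \emph{families} $x,\p^0x,(\p^0)^2x,\dots$. Ch\horn{o}n and Nh\horn{u} \cite{CN} use it to carry computations of the Lannes--Zarati homomorphism from one member of a family to the later ones. That homomorphism approximates the Hurewicz map on the $E_2$-term. To return from such computations to homotopy, one has to know which members of a family survive. The expected answer is the new doomsday conjecture.

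\begin{conjecture}[Minami \cite{Min95,Min99}]\label{con:ndc}
For each $s>0$ there is an $n$ such that no class in the image of $(\p^0)^n$ on the $s$-line detects a nonzero element of the stable stems.
\end{conjecture}

For $s=1$ this follows from the Hopf invariant one theorems \cite{Adams,Liu}. For $s=2$ the hard case is the Kervaire invariant problem, solved by Ravenel \cite{Rav78} for $p\geq5$, by Hill, Hopkins and Ravenel \cite{HHR} for $p=2$, and in the preprint \cite{OAI} for $p=3$. Minami \cite{Min99} proved an analogue for classes that lift through the iterated transfer. Otherwise, progress in higher filtration has been made family by family. Bruner's formulas \cite{BMMS} predict many differentials, but their targets still have to be shown to be nonzero, as Li and Li \cite{LL} did for the family $e_j$. Those formulas do not reach $h_j^3$, for which Burklund and Xu \cite{BX} proved that $d_4(h_j^3)=h_0^3g_{j-2}\neq0$ when $j\geq6$.

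We prove two theorems that apply to every line, at every prime, and need no computation of $\Ext$. Let $\alpha_0\in\Ext^{1,1}$ be the class that detects $p$, so $\alpha_0=h_0$ when $p=2$.

\vspace{.2cm}
\noindent\textbf{Theorem \ref{thm:towers}.}
\textit{For every $s$ there are integers $r$ and $N$ such that $\alpha_0^N\cdot E_r^{s,t}=0$ for all $t>s$.}
\vspace{.2cm}

The same then holds on all later pages, including $E_\infty$. No such bound exists on $E_2$. Indeed, for each $N$, Theorem \ref{thm:kunneth} shows that $\alpha_0^N$ acts nontrivially on almost all members of any family of nonzero classes. So Theorem \ref{thm:towers} says that every such family is involved in differentials of bounded length: its late members support one, or the towers on them are cut off by one. The first alternative occurs at least half of the time.

\vspace{.2cm}
\noindent\textbf{Theorem \ref{thm:half}.}
\textit{For every $s$ there are integers $r$ and $n$ such that, for all $t>0$ divisible by $p^n$,
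\[
\dim E_r^{s,t}\leq\sum_{a<s}(-1)^{s-1-a}\dim\Ext^{a,t}\leq\dim\Ext^{s-1,t}
\]
and
\[
\sum_{a\leq s}\dim E_r^{a,t}\leq\frac12\sum_{a\leq s}\dim\Ext^{a,t}.
\]}

For large $n$, every nonzero class in these groups generates a family of nonzero classes. The theorem bounds the survivors on the $s$-line in terms of the lower lines alone. In particular, Conjecture \ref{con:ndc} holds in all internal degrees in which the $(s-1)$-line vanishes. For example, $\Ext^{2,3\cdot2^j}=0$ at $p=2$, because $h_jh_{j+1}=0$. This alone shows that $h_j^3$ does not survive for large $j$, which is the conjecture of Mahowald settled in \cite{BX}. The known lower lines give further cases.

\vspace{.2cm}
\noindent\textbf{Corollary \ref{cor:two}.}
\textit{Let $p=2$. For all large $j$, each of $d_j$, $e_j$, $p_j$, $D_3(j)$, $p'_j$ and $D_1(j)$ supports a nonzero differential, of length bounded independently of $j$.}
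\vspace{.2cm}

Of the seven indecomposable families on the $4$-line, this leaves $f_j$ and $g_j$. We do not prove Conjecture \ref{con:ndc} in full. The classes that escape Theorem \ref{thm:half} are the values of certain higher Bockstein operations, and the Kervaire classes are among them. Our bounds come from compactness arguments and are not effective.

The proofs have three steps. Let $\hP$ be the perfection of the polynomial part of the dual Steenrod algebra. First, when $t$ is divisible by a high power of $p$, the group $\Ext^{s,t+u}$ is a tensor product of $\Ext^{*,u}$ with the cohomology of $\hP$ (Theorem \ref{thm:kunneth}). Second, $\hP$ lifts canonically to the sphere spectrum, and the lift computes the Adams differentials in these degrees (Theorem \ref{thm:compare}). The differentials between $\alpha_0$-towers thereby become the Bocksteins for the cohomology $\cW^{s,t}$ of $\hP$ with Witt vector coefficients. The last step is that these Bocksteins cancel everything in a bounded number of stages.

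\vspace{.2cm}
\noindent\textbf{Theorem \ref{thm:torsion}.}
\textit{For every $s$ there is an $e$ such that $p^e\,\cW^{s,t}=0$ for all $t>0$.}
\vspace{.2cm}

The reason is a comparison of growth rates. A class modulo $p^N$ involves only about $N$ of the Milnor generators, while the group defined by the first $N$ generators is built from about $\log_2N$ elementary abelian layers.

Several ideas are taken from earlier work. Palmieri \cite{Pal} studied $\Ext$ with $Sq^0$ inverted, and H\horn{u}ng \cite{Hung} predicted that $Sq^0$ stabilizes on each line. The induction over Frobenius kernels follows the pattern of generic cohomology \cite{CPSK}. Spherical Witt vectors are due to Lurie \cite{Ell}, and we map out of them as in the tilting adjunction of \cite{BSY}. Lemma \ref{lm:shear} uses strict Picard elements in the sense of \cite{Car}, and the reduced products of Section \ref{sec:compare} are modelled on the ultraproducts of \cite{BSS}. The differential of Burklund and Xu is the prototype of the higher Bocksteins that appear here.

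Section \ref{sec:prelim} fixes notation and recalls spherical Witt vectors and the spectral sequence of a cosimplicial spectrum. Sections \ref{sec:ext}, \ref{sec:compare} and \ref{sec:witt} carry out the three steps. The main theorems and their applications are in Section \ref{sec:behavior}.

\section{Preliminaries}\label{sec:prelim}
Throughout, $p$ is any prime and $\bH=H\fp$. A statement holds \emph{for highly divisible $t$} if there is an $n$, depending only on the other parameters, such that it holds for all positive integers $t$ divisible by $p^n$.

\subsection{The Steenrod algebra and its perfection}
In the dual Steenrod algebra $A_*$, put $z_i=\xi_i$ for $p$ odd and $z_i=\xi_i^2$ for $p=2$. Then
\[
P=\fp[z_1,z_2,\dots],\qquad |z_i|=2(p^i-1),
\]
is a Hopf subalgebra of $A_*$. Let $P^{(k)}\subset P$ consist of the $p^k$-th powers, and let $A_k$ be its dual. We get surjections of Hopf algebras
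\[
A\to A_0\to A_1\to\cdots,
\]
and $A_k$ is a copy of $A_0$ with degrees multiplied by $p^k$. The perfection of $P$ is the $\Z[1/p]$-graded Hopf algebra
\[
\hP=\fp[z_1^{1/p^\infty},z_2^{1/p^\infty},\dots].
\]

For a commutative Hopf algebra $\Gamma$, let $C^\bullet(\Gamma)$ be the cobar construction. It is a cosimplicial ring with $C^k(\Gamma)=\Gamma^{\otimes k}$. Put
\[
\cH^{s,t}=H^s(C^\bullet(\hP)_t),\qquad t\in\Z[1/p].
\]
The $p$-th power map induces $\p^0$ \cite{May}. It gives isomorphisms $\cH^{s,t}\cong\cH^{s,pt}$ and
\begin{equation}\label{eq:colim}
\cH^{s,t}\cong\colim_n\Ext_{A_0}^{s,p^nt}(\fp,\fp).
\end{equation}

We use the following consequences of the Adams vanishing theorem \cite[Section 3.4]{Rav}. The negative stems of $\Ext$ are zero, the $0$-stem is spanned by the powers of $\alpha_0$, and each positive stem has finite total dimension.

\begin{lemma}\label{lm:compact}
For each $s$ there is a set $D_s\subset\Z$ that is compact in the $p$-adic topology and contains every $t$ with $\Ext^{s,t}\neq0$.
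\end{lemma}
\begin{proof}
By the May spectral sequence \cite[Section 3.2]{Rav}, such a $t$ is a sum of at most $s$ numbers of the form $2a-2b$ or $2a-1$, with $a$ and $b$ powers of $p$. Let $D_s$ consist of all these sums, with $a$ and $b$ ranging over the compact set $\{0,1,p,p^2,\dots\}$.
\end{proof}

\subsection{Spherical Witt vectors}
A \emph{graded ring spectrum} is an $E_\infty$-algebra $T=(T_t)_{t\in\Z[1/p]}$ in graded spectra, for the Day convolution. We call $t$ the weight. Truncations and completions are taken in each weight. We call $T$ \emph{complete} if each $T_t$ is connective and $p$-complete and $\pi_0T_t=\lim_n\pi_0T_t/p^n$. This holds, for instance, if $T$ is connective and $p=0$ in $\pi_0T$.

The following is the graded form of \cite[Example 5.2.7]{Ell}.

\begin{proposition}\label{pro:witt}
Let $R$ be a perfect $\Z[1/p]$-graded commutative $\fp$-algebra. There is a complete graded ring spectrum $\bW(R)$ such that $\bH\wedge\bW(R)$ is the discrete ring $R$. Each $\bW(R)_t$ is the $p$-completion of a wedge of $0$-spheres. For every complete $T$, the map
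\[
\Map(\bW(R),T)\to\Hom(R,\pi_0T/p)
\]
to the set of graded ring homomorphisms is an equivalence.
\end{proposition}
\begin{proof}
Call a connective, $p$-complete graded ring spectrum $V$ a lift of $R$ if $\bH\wedge V=R$. Choose elements of $\pi_0V_t$ over a basis of $R_t$. They define a mod $p$ homology equivalence from a wedge of $0$-spheres to $V_t$. So $V_t$ is the completion of this wedge, and $V$ is complete.

We show that any lift has the universal property. For perfect algebras over a perfect ring, higher Tor groups vanish \cite[Lemma 3.16]{BS}. Hence $S^1\otimes R=R\otimes^L_{R\otimes R}R\simeq R$. All mapping spaces out of the graded $E_\infty$-$\fp$-algebra $R$ are therefore discrete, and its cotangent complex is zero. This complex is $\bH\wedge L_V$, and $L_V$ is connective, so $L_V/p=0$. Thus $\Map(V,-)$ takes any square-zero extension with $p$-complete kernel to an equivalence. The towers $\{\pi_0T/p^n\}$ and $\{\tau_{\leq n}T\}$ consist of such extensions \cite[Section 7.4.1]{HA}, which proves the universal property.

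It remains to find a lift. A free perfect algebra is the monoid algebra of a sum of copies of $\mathbb N[1/p]$, and the completed spherical monoid algebra lifts it. By choosing homogeneous generators and relations, write $R=R_0\otimes_{R_1}\fp$ with $R_0$ and $R_1$ free. The two maps lift by the universal property. The completion of $\bW(R_0)\wedge_{\bW(R_1)}\bW(\fp)$ is then a lift of $R$, again because higher Tor groups vanish.
\end{proof}

It follows that $\bW$ is a functor, and that the universal property also holds for cosimplicial diagrams. The ring $\pi_0\bW(R)/p^N$ is a flat lift of $R$ to $\Z/p^N$, so it is the ring $W_N(R)$ of Witt vectors of length $N$. On spectra whose homotopy groups are $p$-power torsion, the functor $\bW(R)_t\wedge-$ is a direct sum of copies of the identity.

We put
\[
\bW^\bullet=\bW(C^\bullet(\hP)),\qquad K_t^\bullet=\pi_0\bW_t^\bullet,\qquad\cW^{s,t}=H^s(K_t^\bullet).
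\]
The complex $K_t=K_t^\bullet$ consists of $p$-complete torsion-free groups, and $K_t/p=C^\bullet(\hP)_t$. A class in $\cH^{s,t}$ is called \emph{integral} if it comes from $\cW^{s,t}$.

\subsection{The spectral sequence of a cosimplicial spectrum}
A cosimplicial spectrum $Y^\bullet$ has a spectral sequence with
\[
E_2^{s,u}=H^s(\pi_uY^\bullet)=\pi_{u-s}\Tot\tau_{[u,u]}Y^\bullet,\qquad d_r:E_r^{s,u}\to E_r^{s+r,u+r-1}.
\]
Write $E_r=Z_r/B_r$ with $B_r\subset Z_r\subset E_2$. For $I^\bullet=\bH^{\wedge\bullet+1}$ we have $\pi_*I^\bullet=C^\bullet(A_*)$, and we get the Adams spectral sequence.

By d\'ecalage \cite[Section 6]{Lev}, from $E_2$ on this is the spectral sequence of the filtration $\{\Tot\tau_{\geq u}Y^\bullet\}$. In particular, for $e\geq0$,
\begin{align}
Z_{e+2}^{s,u}&=\operatorname{im}\bigl(\pi_{u-s}\Tot\tau_{[u,u+e]}Y^\bullet\to E_2^{s,u}\bigr),\label{eq:Z}\\
B_{e+2}^{s,u}&=\ker\bigl(E_2^{s,u}\to\pi_{u-s}\Tot\tau_{[u-e,u]}Y^\bullet\bigr).\label{eq:B}
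\end{align}

\section{The cohomology of the Steenrod algebra}\label{sec:ext}
This section proves the following description of the $E_2$-term.

\begin{theorem}\label{thm:kunneth}
Fix $s\geq0$ and $u\in\Z$. The following hold for highly divisible $t$.
\begin{enumerate}
\item For $a\leq s$, the maps $\cH^{a,t}\leftarrow\Ext_{A_0}^{a,t}(\fp,\fp)\to\Ext^{a,t}$ are isomorphisms.
\item With this identification, multiplication is an isomorphism
\[
\mu:\bigoplus_{a+b=s}\cH^{a,t}\otimes\Ext^{b,u}\to\Ext^{s,t+u}.
\]
In particular, $\Ext^{s,t+u}=0$ if $u<0$.
\end{enumerate}
\end{theorem}

Since $\cH^{s,t}\cong\cH^{s,pt}$, part (1) shows that every $\cH^{s,t}$ is finite.

Let $F_k\subset H^*(\mathbb CP^\infty)=\fp[y]$ be spanned by the $y^{p^i}$ with $i\geq k$. It is an $A_k$-module, and it corresponds to $F_0$ when $A_k$ is identified with $A_0$. We call an $A_0$-module \emph{small} if it has a finite filtration whose quotients are shifts of subquotients of tensor powers $F_0^{\otimes d}$, $d\geq0$. Since $F_0/F_k$ is finite, we get the same notion if $F_0$ is replaced by $F_k$. An $A_k$-module is called small if it is small over $A_0$. Small modules are closed under shifts, subquotients, extensions and tensor products.

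In the next two proofs, $P^n$ denotes the reduced power, or $Sq^{2n}$ when $p=2$.

\begin{lemma}\label{lm:fg}
A small module is finitely generated.
\end{lemma}
\begin{proof}
Submodules of finitely generated unstable modules are finitely generated \cite[Theorem 1.8.1]{Sch}. So it suffices to show that $F_0^{\otimes d}$ is generated by the monomials $y_1^{p^{a_1}}\cdots y_d^{p^{a_d}}$ with all $a_i<d$.

If some $a_i\geq d$, there are $l$ and $j\geq0$ such that $a_l=j+1$ and no $a_i$ equals $j$. Replace $a_l$ by $j$ and apply $P^{p^j}$. The result is the original monomial plus monomials with a larger value of $\sum a_i$. There are finitely many monomials in each degree, so descending induction on $\sum a_i$ finishes the proof.
\end{proof}

\begin{lemma}\label{lm:tor}
The $A_k$-module $\Tor_b^A(A_k,\fp)$ is small. So is $\Tor_b^{A_j}(A_k,M)$, for $j\leq k$ and any small $A_j$-module $M$.
\end{lemma}
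\begin{proof}
By the change of rings spectral sequence, it is enough to treat $\Tor_b^A(A_0,\fp)$ and $\Tor_b^{A_j}(A_{j+1},M)$. After filtering $M$, we may assume that it is an $A_{j+1}$-module. Then
\[
\Tor_b^{A_j}(A_{j+1},M)\cong\Tor_b^{A_j}(A_{j+1},\fp)\otimes M.
\]
After regrading, we are left with $\Tor_b^A(A_0,\fp)$ and $\Tor_b^{A_0}(A_1,\fp)$. These are the homology groups of the Hopf kernels
\[
E(Q_0,Q_1,\dots)\qquad\text{and}\qquad\fp[m_1,m_2,\dots]/(m_1^p,m_2^p,\dots),
\]
with the conjugation action, where $m_i$ is the primitive dual to $z_i$. Milnor's product formula gives
\[
[P^n,Q_i]=Q_{i+1}P^{n-p^i},\qquad[P^n,m_i]=m_{i+1}P^{n-p^i}.
\]
So for $b=1$ the two modules are $\Sigma^{-1}F_0$ and $\Sigma^{-2}F_1$.

The cohomology of the first kernel is generated by $H^1$, as is that of the second when $p=2$. For $p$ odd, the cohomology of the second is generated by $H^1$ and by $\beta\p^0H^1$, which is equivariantly the Frobenius twist of $H^1$ \cite[I.4.27]{Jan}. Hence each homology group embeds in a finite sum of tensor products of $\Sigma^{-1}F_0$, $\Sigma^{-2}F_1$ and $\Sigma^{-2p}F_2$.
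\end{proof}

\begin{lemma}\label{lm:vanish}
Let $M$ be a small $A_j$-module concentrated in degrees greater than $u$. Then $\Ext_{A_j}^{s,t+u}(M,\fp)=0$ for highly divisible $t$.
\end{lemma}
\begin{proof}
We use induction on $s$, for all $j$, $M$ and $u$ at once. By Lemma \ref{lm:fg}, there is a $k\geq j$ such that $M$ is generated in degrees strictly between $u$ and $u+p^k$. Put $M_b=\Tor_b^{A_j}(A_k,M)$, and consider the spectral sequence
\[
\Ext_{A_k}^a(M_b,\fp)\Longrightarrow\Ext_{A_j}^{a+b}(M,\fp).
\]
The algebra $A_k$ lies in degrees divisible by $p^k$. So $M_0$ vanishes in degrees congruent to $u$ modulo $p^k$, and it contributes nothing in degree $t+u$ if $p^k\mid t$. The other terms with $a+b=s$ have $a<s$. Each $M_b$ is small by Lemma \ref{lm:tor} and lies in degrees greater than $u$, so these terms vanish by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kunneth}]
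Choose $k\geq0$ with $p^k>|u|$. Let $M_b$ be the summand of $\Tor_b^A(A_k,\fp)$ in degrees congruent to $u$ modulo $p^k$. It lies in degrees at least $u$. In internal degrees congruent to $u$, there is a spectral sequence
\[
\Ext_{A_k}^a(M_b,\fp)\Longrightarrow\Ext_A^{a+b}(\fp,\fp)
\]
of modules over $\Ext_{A_k}(\fp,\fp)$. In internal degree $u$ it is concentrated on the line $a=0$. So $\Ext^{b,u}$ is dual to the degree $u$ part of $M_b$.

Apply Lemma \ref{lm:vanish} to the submodule of $M_b$ in degrees greater than $u$. For highly divisible $t$ and $a+b\leq s$, it shows that multiplication is an isomorphism
\[
\Ext_{A_k}^{a,t}(\fp,\fp)\otimes\Ext^{b,u}\to\Ext_{A_k}^{a,t+u}(M_b,\fp).
\]
Thus in internal degree $t+u$, all classes of total degree at most $s$ are permanent cycles. No differential enters or leaves total degree $s$, and so multiplication is an isomorphism
\begin{equation}\label{eq:kun}
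\bigoplus_{a+b=s}\Ext_{A_k}^{a,t}(\fp,\fp)\otimes\Ext^{b,u}\to\Ext^{s,t+u}.
\end{equation}

Take $u=0$. We find that, for each fixed $k\geq0$, the map $\Ext_{A_k}^{s,t}(\fp,\fp)\to\Ext^{s,t}$ is bijective for highly divisible $t$. Comparing $k=0$ and $k=1$, we see that the same holds for
\[
\p^0:\Ext_{A_0}^{s,t/p}(\fp,\fp)\to\Ext_{A_0}^{s,t}(\fp,\fp).
\]
With \eqref{eq:colim} this proves (1), and \eqref{eq:kun} then gives (2).
\end{proof}

\section{The Adams spectral sequence in highly divisible degrees}\label{sec:compare}
Let $E_r^{s,u}(t)=Z_r^{s,u}(t)/B_r^{s,u}(t)$ be the spectral sequence of the diagonal cosimplicial spectrum $\bW_t^\bullet\wedge I^\bullet$. Its homotopy groups are $C^\bullet(\hP)_t\otimes C^\bullet(A_*)$. By the Eilenberg--Zilber theorem,
\[
E_2^{s,u}(t)=\bigoplus_{a+b=s}\cH^{a,t}\otimes\Ext^{b,u},
\]
which is the source of $\mu$.

\begin{theorem}\label{thm:compare}
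Fix $r\geq2$, $s$ and $u$. For highly divisible $t$, the isomorphism $\mu$ carries $Z_r^{s,u}(t)$ and $B_r^{s,u}(t)$ onto the groups $Z_r^{s,t+u}$ and $B_r^{s,t+u}$ of the Adams spectral sequence.
\end{theorem}

Proposition \ref{pro:witt} concerns $\pi_0$, whereas the powers of the $z_i$ lie in high homotopy groups of $I^\bullet$. The following lemma moves them to degree zero without losing commutativity.

\begin{lemma}\label{lm:shear}
Fix $m\geq0$. There are an integer $N=2p^c$ and a functor $T$ from $p$-local $E_\infty$-rings to graded ring spectra such that, naturally in $X$,
\[
T(X)_a\simeq\begin{cases}\Sigma^{-a}\tau_{[a,a+m]}X,&a\in N\Z,\\0,&\text{otherwise.}\end{cases}
\]
In weight zero this is an equivalence of $E_\infty$-rings, and the product on $\pi_*T(X)$ is induced by that of $\pi_*X$.
\end{lemma}
\begin{proof}
Let $U=\tau_{\leq m}S_{(p)}$. Its Picard spectrum has $\tau_{\leq1}\pic(U)=\pic(H\Z_{(p)})$. It has finitely many nonzero higher homotopy groups, and they are finite $p$-groups. The commutative algebra $\Z_{(p)}[x^{\pm1}]$ with $|x|=-2$ defines a map of spectra $H\Z\to\tau_{\leq1}\pic(U)$. The obstruction to lifting this map to $\pic(U)$ lies in
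\[
[H\Z,\Sigma\tau_{\geq2}\pic(U)],
\]
a group that is killed by some $p^c$. So $p^c$ times the map lifts. The lift is a symmetric monoidal functor from $\Z$ to $U$-modules, with $1\mapsto\Sigma^{-N}U$. It gives a graded ring spectrum $L$ with $L_a=\Sigma^{-a}U$ for $a\in N\Z$ and $L_a=0$ otherwise. As generators of the $U$-modules $L_a$ we take the powers of one generator of $L_N$.

The Whitehead tower is multiplicative, so $(\tau_{\geq a}X)_{a\in N\Z}$ is a graded ring spectrum as well. Its weightwise smash product with $L$ is connective, and we define
\[
T(X)_a=\tau_{\leq m}(L_a\wedge\tau_{\geq a}X).
\]
For a connective $p$-local spectrum $Y$, the map $Y\to U\wedge Y$ is an equivalence on $\tau_{\leq m}$. Taking $Y=\Sigma^{-a}\tau_{\geq a}X$ gives the stated equivalences. They respect products because the chosen generators do.
\end{proof}

For a sequence of spectra or abelian groups, put
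\[
\rprod X_n=\colim_k\prod_{n\geq k}X_n.
\]
This \emph{reduced product} is exact and lax symmetric monoidal, and it commutes with homotopy groups. So it commutes with the formation of $E_2$, $Z_r$ and $B_r$.

\begin{proof}[Proof of Theorem \ref{thm:compare}]
Suppose that the statement fails for each member of a sequence of positive integers $t_n$ with $p^{2n}\mid t_n$. If $t$ is odd and highly divisible, both $E_2$-terms are zero. So we may assume that all $t_n$ are even.

Put $m=|u|+(r+1)^2$, and take $N$ and $T$ from Lemma \ref{lm:shear}. For each $j\in\Z[1/p]$, we have $jt_n\in N\Z$ for almost all $n$. Define two cosimplicial graded ring spectra, with weight $j$, by
\[
V_j^\bullet=\rprod\bigl(\bW_{jt_n}^\bullet\wedge I^\bullet\bigr),\qquad T_j^\bullet=\rprod T(I^\bullet)_{jt_n}.
\]
Both are connective, and both are algebras over $I^\bullet$ placed in weight zero. In particular, they are complete. We have
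\[
\pi_0V_j^\bullet=\rprod C^\bullet(\hP)_{jt_n},\qquad\pi_0T_j^\bullet=\rprod C^\bullet(A_*)_{jt_n}.
\]
These two cosimplicial graded rings have the common subring
\[
R_j^\bullet=\bigcup_{i\geq0}\ \rprod C^\bullet(P^{(n-i)})_{jt_n}.
\]
It is perfect, since taking a $p$-th root only increases $i$ by one. By Proposition \ref{pro:witt}, the inclusions lift to maps from $\bW(R^\bullet)$ to $V^\bullet$ and to $T^\bullet$. Extend these linearly over $I^\bullet$ and take weight one. We obtain maps of cosimplicial spectra
\[
\rprod(\bW_{t_n}^\bullet\wedge I^\bullet)\xleftarrow{f}\bW(R^\bullet)_1\wedge I^\bullet
\xrightarrow{g}\rprod\Sigma^{-t_n}\tau_{\leq t_n+m}I^\bullet\xleftarrow{h}\rprod\Sigma^{-t_n}I^\bullet,
\]
where $g$ factors through $T_1^\bullet$ and $h$ is truncation.

We compute their effect on $E_2$. After regrading, the map
\[
H^a(C^\bullet(P^{(n-i)})_{t_n})\to\cH^{a,t_n}
\]
is the first map of Theorem \ref{thm:kunneth}(1), in degree $t_n/p^{n-i}$. This degree is divisible by $p^n$, so the map is bijective for almost all $n$. Therefore $H^a(R_1^\bullet)=\rprod\cH^{a,t_n}$. The homotopy groups of the source of $f$ are $R_1^\bullet\otimes C^\bullet(A_*)$, and $\Ext^{*,v}$ is finite for each $v$. Hence $f$ is an isomorphism on $E_2$.

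The map $h$ is an isomorphism on $E_2^{*,v}$ for $v\leq m$. In the same range, $g$ is given on homotopy groups by multiplication in $C^\bullet(A_*)$. So $h^{-1}gf^{-1}$ is the reduced product of the maps $\mu$. By Theorem \ref{thm:kunneth}(2), $g$ is also an isomorphism on $E_2^{*,v}$ for all $v\leq m$, including negative $v$.

Recall that $d_k$ changes $v$ by $k-1$. By induction on $k$, a map of spectral sequences that is bijective on $E_2^{*,v}$ for $v\leq m$ is bijective on $Z_k^{*,v}$ and $B_k^{*,v}$ for $v\leq m-k^2$. Applying this to $f$, $g$ and $h$ gives
\[
\rprod\mu(Z_r^{s,u}(t_n))=\rprod Z_r^{s,t_n+u},\qquad\rprod\mu(B_r^{s,u}(t_n))=\rprod B_r^{s,t_n+u}.
\]
Two sequences of subgroups with the same reduced product agree for almost all $n$. This contradicts the choice of the $t_n$.
\end{proof}

\section{The cohomology with Witt vector coefficients}\label{sec:witt}
Since the groups $\cH^{s,t}$ are finite, each $\cW^{s,t}$ is a finitely generated $\Z_p$-module. The Frobenius gives $\cW^{s,t}\cong\cW^{s,pt}$, and there are exact sequences
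\begin{equation}\label{eq:uct}
0\to\cW^{s,t}/p^N\to H^s(K_t/p^N)\to\cW^{s+1,t}[p^N]\to0.
\end{equation}
Note also that $\cW^{0,t}=0$ for $t>0$.

\begin{theorem}\label{thm:torsion}
For every $s$ there is an $e$ such that $p^e\,\cW^{s,t}=0$ for all $t>0$.
\end{theorem}

Let $\hP(m)\subset\hP$ be the perfect Hopf subalgebra generated by $z_1,\dots,z_m$.

\begin{lemma}\label{lm:log}
For $s,m,N\geq1$, the group $H^s(W_N(C^\bullet(\hP(m))))$ is killed by $p^{s^2\ell}$, where $\ell=1+\lfloor\log_2m\rfloor$.
\end{lemma}
\begin{proof}
For a perfect $\fp$-algebra $R$, let $G_m(R)=\Hom(\hP(m),R)$, ignoring gradings. This is the group of series
\[
x+a_1x^p+\dots+a_mx^{p^m}\pmod{x^{p^{m+1}}}
\]
under composition. The kernel $V$ of the surjection $G_m(R)\to G_{\lfloor m/2\rfloor}(R)$ is an elementary abelian $p$-group, because composition there adds the coefficients. So $p$ kills $H_b(V;\Z)$ for $b>0$. By the Hochschild--Serre spectral sequence, $p^b$ kills the kernel of
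\[
H_b(G_m(R);\Z)\to H_b(G_{\lfloor m/2\rfloor}(R);\Z).
\]
We reach the trivial group after $\ell$ such steps. Hence $p^{b\ell}$ kills $H_b(G_m(R);\Z)$ for $b>0$.

Now work in the category of functors from countable perfect $\fp$-algebras to abelian groups. The terms $\Z[G_m^k]$ of the bar complex are projective, and
\[
\Hom(\Z[G_m^k],W_N)=W_N(C^k(\hP(m)))
\]
by the Yoneda lemma. So there is a spectral sequence
\[
\Ext^a(H_b(G_m(-);\Z),W_N)\Longrightarrow H^{a+b}(W_N(C^\bullet(\hP(m)))).
\]
The constant functor $\Z=\Z[G_m^0]$ is projective, so the row $b=0$ contributes only in degree zero. The group in degree $s$ is therefore killed by $p^{\ell(1+2+\dots+s)}$.
\end{proof}

\begin{lemma}\label{lm:finite}
The group $\cW^{s,t}$ is finite for $t>0$.
\end{lemma}
\begin{proof}
Let $s\geq1$. Multiply $t$ by a power of $p$ so that it is an integer and
\[
C^\bullet(P)_{p^it}\to C^\bullet(\hP)_{p^it}
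\]
is an isomorphism on cohomology in degrees at most $s+1$, for all $i\geq0$. This is possible by Theorem \ref{thm:kunneth}(1).

The Teichm\"uller lift of a homogeneous element $f$ is homogeneous, since it is the $p^N$-th power of any lift of $f^{1/p^N}$. Thus $K_t/p^N$ consists of the Witt vectors $(f_0,\dots,f_{N-1})$ with $f_i\in C^\bullet(\hP)_{p^it}$. Consider the subcomplex of those with all $f_i$ in $C^\bullet(P)$. By the Verschiebung filtration, the quotient complex has no cohomology in degrees at most $s$. So every class in $H^s(K_t/p^N)$ comes from this subcomplex.

The generator $z_k$ occurs in the subcomplex only if $|z_k|\leq p^{N-1}t$. Hence the subcomplex lies in $W_N(C^\bullet(\hP(N+c)))$, with $c=\lceil\log_pt\rceil$. By Lemma \ref{lm:log} and \eqref{eq:uct}, the group $\cW^{s,t}/p^N$ is killed by $p^{e(N)}$, where
\[
e(N)=s^2(1+\lfloor\log_2(N+c)\rfloor).
\]
For large $N$ we have $e(N)<N$. Therefore $\cW^{s,t}$ has no summand $\Z_p$.
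\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
Choose $n$ such that Theorem \ref{thm:kunneth}(1) identifies $\cH^{a,t}$ with $\Ext^{a,t}$ whenever $a\leq s+1$ and $p^n\mid t$. These identifications respect products. By Frobenius invariance, it is enough to consider positive integers $t$ of $p$-adic valuation exactly $n$. If $\cW^{s,t}\neq0$, then $\cH^{s,t}\neq0$, so $t\in D_s$. The elements of $D_s$ of valuation $n$ form a compact set of nonzero integers. Hence it suffices to bound the exponent in some $p$-adic neighborhood of each such element $u$. Lemma \ref{lm:finite} deals with $t=u$, so we take $t=t'+u$ with $t'$ highly divisible.

If $u<0$, then $\cH^{s,t}=0$ by Theorem \ref{thm:kunneth}(2), and so $\cW^{s,t}=0$.

If $u>0$, the same theorem shows that the cup product
\[
K_{t'}\otimes_{\Z_p}K_u\to K_t
\]
is an isomorphism on mod $p$ cohomology in degrees at most $s+1$. Its cone has no mod $p^N$ cohomology in degrees at most $s$, for any $N$. So
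\[
H^s(K_{t'}/p^N\otimes K_u)\to H^s(K_t/p^N)
\]
is onto. In the derived category of $\Z_p$, the complex $K_u$ is the sum of its shifted cohomology groups $\cW^{a,u}[-a]$. Only the summands with $a\leq s+1$ can contribute to the left side. By Lemma \ref{lm:finite}, they are killed by some $p^e$ that depends only on $s$ and $u$. By \eqref{eq:uct}, $p^e$ kills $\cW^{s,t}/p^N$ for all $N$, and hence it kills $\cW^{s,t}$.
\end{proof}

\section{The behavior of the Adams differentials}\label{sec:behavior}
\subsection{The towers on a fixed line}
\begin{theorem}\label{thm:towers}
For every $s$ there are integers $r$ and $N$ such that $\alpha_0^N\cdot E_r^{s,t}=0$ for all $t>s$.
\end{theorem}

We first determine what happens to the towers in the spectral sequences $E_r(t)$. For $0\leq u\leq v$, put
\[
S[u,v]=\Tot\tau_{[u,v]}I^\bullet.
\]
We have $\pi_kS[w,w]=\Ext^{w-k,w}$. So $S[u,v]$ is connective, and its homotopy groups are finite $p$-groups. The class $\alpha_0^w$ detects $p^w$ and is not a boundary. It follows that
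\begin{equation}\label{eq:pi0}
\pi_0S[u,v]=p^u\Z/p^{v+1}\Z,
\end{equation}
compatibly with the natural maps.

In internal degree $v$, the normalized cobar complex of $A_*$ ends in cosimplicial degree $v$, where it is spanned by a representative of $\alpha_0^v$. The inclusion of this last term is a map $\iota_v:\bH\to S[v,v]$.

\begin{lemma}\label{lm:split}
Fix $e\geq1$. For all large $v$, the composite
\[
\bH\xrightarrow{\iota_v}S[v,v]\to S[v-e,v]
\]
factors through the map $\bH\to H\Z/p^{e+1}$ given by $1\mapsto p^e$.
\end{lemma}
\begin{proof}
Put $u=v-e$. Take $v$ so large that $u\geq2$ and $\Ext^{w-k,w}=0$ for $w\geq u$ and $1\leq k\leq e$. Let $X_a$ be the fiber of
\[
S[u,v]\to\Tot_{a-1}\tau_{[u,v]}I^\bullet.
\]
The spectral sequence for $\pi_*X_a$ starts with the normalized cobar complex in the bidegrees $(b,w)$ with $b\geq a$ and $u\leq w\leq v$. For $b>a$, its $E_2$-term is $\Ext^{b,w}$.

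It follows that the homotopy of $X_u$ lies in degrees $0,\dots,e$. The group $\pi_0X_u$ has order at most $p^{e+1}$ and maps onto $\pi_0S[u,v]$, so it is $\Z/p^{e+1}$. For $1\leq k\leq e$, the map $\pi_kX_u\to\pi_kX_{u-1}$ is zero. Indeed, its image has filtration at least $u$, where the $E_2$-term for $X_{u-1}$ vanishes in the $k$-stem.

The fiber $J$ of $X_u\to X_{u-1}$ is a shift of a summand of $\tau_{[u,v]}I^{u-1}$. It is therefore a wedge of shifts of $\bH$. Since $\pi_kJ\to\pi_kX_u$ is onto for $1\leq k\leq e$, some wedge summand of $J$ maps by an equivalence to $\tau_{\geq1}X_u$. Thus $\tau_{\geq1}X_u\to X_{u-1}$ is null, and $X_u\to S[u,v]$ factors through $\tau_{\leq0}X_u=H\Z/p^{e+1}$.

By construction, the composite in the statement lifts to $X_u$. The resulting map $\bH\to H\Z/p^{e+1}$ is determined by its effect on $\pi_0$, which is given by \eqref{eq:pi0}.
\end{proof}

\begin{proposition}\label{pro:model}
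Fix $s$, and choose $e\geq1$ such that $p^e$ kills $\cW^{a,t}$ for all $a\leq s+1$ and $t>0$. There is a $v_0$ such that the following hold for all $a\leq s$, $t>0$ and $x\in\cH^{a,t}$.
\begin{enumerate}
\item If $x\otimes\alpha_0^v\in Z_{e+2}(t)$ for some $v\geq0$, then $x$ is integral.
\item If $x$ is integral and $v\geq v_0$, then $x\otimes\alpha_0^v\in B_{e+2}(t)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\Gamma_t(X)=\Tot(\bW_t^\bullet\wedge X)$, so that $\pi_{-a}\Gamma_t(H\Z/p^N)=H^a(K_t/p^N)$. On $p$-power torsion spectra, $\bW_t^k\wedge-$ is a sum of copies of the identity. It therefore commutes with truncations, and with totalizations of cosimplicial spectra that are uniformly bounded above. Totalizing a bicosimplicial spectrum along its diagonal, we get
\[
\Tot\tau_{[u,v]}(\bW_t^\bullet\wedge I^\bullet)\simeq\Gamma_t(S[u,v]).
\]
Up to sign, the class $x\otimes\alpha_0^v\in\pi_{-a}\Gamma_t(S[v,v])$ is the image of $x$ under $\iota_v$.

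In case (1), this class lifts to $\pi_{-a}\Gamma_t(S[v,v+e])$ by \eqref{eq:Z}. Apply $\tau_{\leq0}$ to the coefficients and use \eqref{eq:pi0}. We find that $x$ lifts to a class $x'\in H^a(K_t/p^{e+1})$. The obstruction in $\cW^{a+1,t}$ to the integrality of $x$ is $p^e$ times the integral Bockstein of $x'$. So it is zero.

In case (2), let $\tilde x\in\cW^{a,t}$ lift $x$. The map $\bH\to H\Z/p^{e+1}$ sends $x$ to the reduction of $p^e\tilde x=0$. By Lemma \ref{lm:split}, for $v\geq v_0(e)$ the class $x\otimes\alpha_0^v$ maps to zero in $\pi_{-a}\Gamma_t(S[v-e,v])$. Now use \eqref{eq:B}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:towers}]
Take $e$ and $v_0$ as in Proposition \ref{pro:model}, which is possible by Theorem \ref{thm:torsion}. Put $r=e+2$. By Lemma \ref{lm:compact}, it is enough to find for each $u\in D_s$ an $N$ that works for all $t>s$ in some $p$-adic neighborhood of $u$.

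Choose $N\geq v_0$ such that $\alpha_0^N$ kills $\Ext^{b,u}$ for all $b\neq u$. This is possible because each positive stem is finite-dimensional. It settles the case $t=u$.

Now let $t=t'+u$ with $t'$ highly divisible, and let $z\in Z_r^{s,t}$. By Theorem \ref{thm:kunneth}, $z$ is a sum of products of classes in $\cH^{s-b,t'}$ and $\Ext^{b,u}$. After multiplication by $\alpha_0^N$, only the term with $b=u$ can remain. So either $\alpha_0^Nz=0$, or $0\leq u\leq s$ and
\[
\alpha_0^Nz=\mu(x\otimes\alpha_0^{u+N})\qquad\text{for some }x\in\cH^{s-u,t'}.
\]
In the second case we use Theorem \ref{thm:compare} in bidegree $(s+N,u+N)$. Since $\alpha_0^Nz\in Z_r$, we have $x\otimes\alpha_0^{u+N}\in Z_r(t')$. By Proposition \ref{pro:model}, $x$ is integral, and therefore $x\otimes\alpha_0^{u+N}\in B_r(t')$. Hence $\alpha_0^Nz\in B_r$.
\end{proof}

\subsection{The new doomsday conjecture}
\begin{theorem}\label{thm:half}
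For every $s$ there are integers $r$ and $n$ such that, for all $t>0$ divisible by $p^n$,
\[
\dim E_r^{s,t}\leq\sum_{a<s}(-1)^{s-1-a}\dim\Ext^{a,t}\leq\dim\Ext^{s-1,t}
\]
and
\[
\sum_{a\leq s}\dim E_r^{a,t}\leq\frac12\sum_{a\leq s}\dim\Ext^{a,t}.
\]
More precisely, every class in $\Ext^{s,t}\cong\cH^{s,t}$ that survives to $E_r$ is integral, and the alternating sum is the dimension of the space of integral classes.
\end{theorem}
\begin{proof}
Take $r=e+2$ as before, and let $t$ be highly divisible. For $a\leq s$, Theorem \ref{thm:compare} with $u=0$ and Proposition \ref{pro:model}(1) with $v=0$ show that $Z_r^{a,t}$ consists of integral classes. The integral classes form a space of dimension $k_a=\dim\cW^{a,t}/p$.

The groups $\cW^{a,t}$ are finite, so \eqref{eq:uct} gives
\[
\dim\Ext^{a,t}=k_a+k_{a+1},\qquad k_0=0.
\]
Thus $k_s$ is the alternating sum in the statement, and $k_s\leq\dim\Ext^{s-1,t}$. Finally,
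\[
\sum_{a\leq s}\dim\Ext^{a,t}=2\sum_{a\leq s}k_a+k_{s+1}\geq2\sum_{a\leq s}\dim E_r^{a,t}.\qedhere
\]
\end{proof}

\subsection{Applications to the low lines}
Let $p=2$. By Wang \cite{Wang} and Lin \cite{Lin}, in filtration at most four the algebra $\Ext$ is generated by the classes $h_j\in\Ext^{1,2^j}$ and $c_j\in\Ext^{3,11\cdot2^j}$, and by the classes
\[
d_j,\ e_j,\ f_j,\ g_{j+1},\ p_j,\ D_3(j),\ p'_j
\]
of filtration four. The internal degrees of the latter are $2^j$ times $18$, $21$, $22$, $24$, $37$, $65$ and $73$. The only relations in this range are
\[
h_ih_{i+1}=0,\qquad h_ih_{i+2}^2=0,\qquad h_{i+1}^3=h_i^2h_{i+2},\qquad h_i^2h_{i+3}^2=0,
\]
and $h_jc_i=0$ for $j=i-1,i,i+2,i+3$. We also consider the indecomposable family $D_1(j)\in\Ext^{5,57\cdot2^j}$ of \cite{Chen}.

\begin{corollary}\label{cor:two}
Let $p=2$. For all large $j$, each of $d_j$, $e_j$, $p_j$, $D_3(j)$, $p'_j$ and $D_1(j)$ supports a nonzero differential, of length bounded independently of $j$.
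\end{corollary}
\begin{proof}
The description above gives $\Ext^{4,57\cdot2^j}=0$. By Theorem \ref{thm:half}, this settles $D_1(j)$.

Let $\beta$ be the mod $2$ Bockstein of the complexes $K_t$. It is a derivation, and its values are integral. The identity $[a+b]=[a]+[b]+2[(ab)^{1/2}]$ in $W_2$ gives $\beta h_n=h_{n-1}^2$. Using Theorem \ref{thm:half} for the dimensions, we obtain the following table for large $n$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{|c|c|c|l|}
\hline
\text{Family}&t/2^n&\dim\Ext^{a,t},\ a=1,2,3&\text{Basis of the integral classes in }\Ext^{4,t}\\
\hline
d&9&0,\ 1,\ 1&\text{empty}\\
e&21&0,\ 0,\ 1&\beta(h_nh_{n+2}h_{n+4})=h_{n-1}^2h_{n+2}h_{n+4}\\
p&37&0,\ 0,\ 1&\beta(h_nh_{n+2}h_{n+5})=h_{n-1}^2h_{n+2}h_{n+5}\\
D_3&65&0,\ 1,\ 2&\beta(h_nh_{n+5}^2)=h_{n-1}^2h_{n+5}^2\\
p'&73&0,\ 0,\ 1&\beta(h_nh_{n+3}h_{n+6})=h_{n-1}^2h_{n+3}h_{n+6}\\
\hline
\end{array}
\]
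In each row, every integral class is decomposable. So no indecomposable class in these degrees survives to $E_r$.
\end{proof}

The family $e_j$ was treated in \cite{LL}, with an explicit differential. For $d_j$, Bruner's formula gives $d_2(d_j)=0$ \cite[Example 1.23]{BX}, so the differential found here is a longer one.

At odd primes we get a result on the $4$-line without computing that line.

\begin{corollary}\label{cor:odd}
Let $p$ be odd and $s\in\{3,4\}$. There is an $r$ such that $E_r^{s,t}=0$ for all highly divisible $t=2(p-1)m$ for which $m$ has at least $s$ nonzero digits in base $p$.
\end{corollary}
\begin{proof}
We use the computations of Liulevicius \cite{Liu} and Aikawa \cite{Aik}, which are recalled in \cite[Sections 3 and 6]{CN}. If $\Ext^{2,2(p-1)m}\neq0$, then $m$ has the form $p^i+p^j$, $2p^{i+1}+p^i$, $p^{i+1}+2p^i$ or $p^{i+1}$. So $m$ has at most two nonzero digits. The group $\Ext^{3,2(p-1)m}$ is spanned by products of such classes with some $h_j$, and by indecomposable classes for which $m$ has at most three nonzero digits. Adding $p^j$ to a number increases its count of nonzero digits by at most one. Hence $\Ext^{s-1,t}=0$ under our hypothesis, and Theorem \ref{thm:half} applies.
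\end{proof}

In the notation of \cite{CN}, the case $s=3$ includes the families $h_{i;3,2,1}$, $h_{i;2,2,1}$, $h_{i;1,3,1}$, $h_{i;2,1,2}$ and $h_{i;1,2,3}$.

\begin{thebibliography}{99}
\bibitem{Adams} J. F. Adams, \emph{On the non-existence of elements of Hopf invariant one}, Ann. of Math. \textbf{72} (1960), 20--104.
\bibitem{Aik} T. Aikawa, \emph{$3$-dimensional cohomology of the mod $p$ Steenrod algebra}, Math. Scand. \textbf{47} (1980), 91--115.
\bibitem{BSS} T. Barthel, T. M. Schlank and N. Stapleton, \emph{Chromatic homotopy theory is asymptotically algebraic}, Invent. Math. \textbf{220} (2020), 737--845.
\bibitem{BS} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. \textbf{209} (2017), 329--423.
\bibitem{BMMS} R. R. Bruner, J. P. May, J. E. McClure and M. Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176, Springer, 1986.
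\bibitem{BSY} R. Burklund, T. M. Schlank and A. Yuan, \emph{The chromatic Nullstellensatz}, arXiv:2207.09929.
\bibitem{BX} R. Burklund and Z. Xu, \emph{The Adams differentials on the classes $h_j^3$}, Invent. Math. \textbf{239} (2025), 1--77.
\bibitem{Car} S. Carmeli, \emph{On the strict Picard spectrum of commutative ring spectra}, arXiv:2208.03073.
\bibitem{Chen} T.-W. Chen, \emph{Determination of $\Ext_A^{5,*}(\Z/2,\Z/2)$}, Topology Appl. \textbf{158} (2011), 660--689.
\bibitem{CN} P. H. Ch\horn{o}n and P. B. Nh\horn{u}, \emph{The cohomology of the Steenrod algebra and the mod $p$ Lannes--Zarati homomorphism}, arXiv:1905.00819.
\bibitem{CPSK} E. Cline, B. Parshall, L. Scott and W. van der Kallen, \emph{Rational and generic cohomology}, Invent. Math. \textbf{39} (1977), 143--163.
\bibitem{HHR} M. A. Hill, M. J. Hopkins and D. C. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. \textbf{184} (2016), 1--262.
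\bibitem{Hung} N. H. V. H\horn{u}ng, \emph{The cohomology of the Steenrod algebra and representations of the general linear groups}, Trans. Amer. Math. Soc. \textbf{357} (2005), 4065--4089.
\bibitem{Jan} J. C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.
\bibitem{Lev} M. Levine, \emph{The Adams--Novikov spectral sequence and Voevodsky's slice tower}, Geom. Topol. \textbf{19} (2015), 2691--2740.
\bibitem{LL} R. Li and Y. Li, \emph{The Adams differentials on the $e$-family}, arXiv:2602.20184.
\bibitem{Lin} W.-H. Lin, \emph{$\Ext_A^{4,*}(\Z/2,\Z/2)$ and $\Ext_A^{5,*}(\Z/2,\Z/2)$}, Topology Appl. \textbf{155} (2008), 459--496.
\bibitem{Liu} A. Liulevicius, \emph{The factorization of cyclic reduced powers by secondary cohomology operations}, Mem. Amer. Math. Soc. \textbf{42} (1962).
\bibitem{HA} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem{Ell} J. Lurie, \emph{Elliptic cohomology II: orientations}, 2018.
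\bibitem{May} J. P. May, \emph{A general algebraic approach to Steenrod operations}, Lecture Notes in Math. 168, Springer, 1970, 153--231.
\bibitem{Min95} N. Minami, \emph{The Adams spectral sequence and the triple transfer}, Amer. J. Math. \textbf{117} (1995), 965--985.
\bibitem{Min99} N. Minami, \emph{The iterated transfer analogue of the new doomsday conjecture}, Trans. Amer. Math. Soc. \textbf{351} (1999), 2325--2351.
\bibitem{OAI} OpenAI, \emph{The Kervaire invariant problem at the prime three}, preprint, 2026, \url{https://github.com/openai/math}.
\bibitem{Pal} J. H. Palmieri, \emph{The Lambda algebra and $Sq^0$}, Geom. Topol. Monogr. \textbf{11} (2007), 201--216.
\bibitem{Rav78} D. C. Ravenel, \emph{The non-existence of odd primary Arf invariant elements in stable homotopy}, Math. Proc. Cambridge Philos. Soc. \textbf{83} (1978), 429--443.
\bibitem{Rav} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, second edition, AMS Chelsea, 2004.
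\bibitem{Sch} L. Schwartz, \emph{Unstable modules over the Steenrod algebra and Sullivan's fixed point set conjecture}, University of Chicago Press, 1994.
\bibitem{Wang} J. S. P. Wang, \emph{On the cohomology of the mod $2$ Steenrod algebra and the non-existence of elements of Hopf invariant one}, Illinois J. Math. \textbf{11} (1967), 480--490.
\end{thebibliography}
\end{document}
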